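\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\An}{\mathbb A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tl}{\tilde}

\begin{document}

\title[Critical attractors with arbitrary rotation number]{Critical attractors of dissipative annulus maps with arbitrary rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer Pujals' question on critical invariant circles for all irrational rotation numbers. To a family of small two-dimensional perturbations of nearly critical circle maps we associate a smooth family of circle maps. The attractor of a two-dimensional map is minimal if and only if the associated circle map is a homeomorphism without periodic points. In that case the attractor is a Jordan curve, and the dynamics on it is conjugate to the circle map. The size of the perturbation does not depend on the rotation number. In the dissipative Arnold family, the parameters with a minimal attractor of a given irrational rotation number form an arc. The attractor is a smooth circle along this arc, except at one endpoint, where it is critical.
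\end{abstract}

\maketitle

\section{Preliminaries}
\subsection{Introduction}

This paper concerns what happens to a critical circle map when it is thickened to a dissipative map of an annulus. By a critical circle map we mean a smooth orientation preserving homeomorphism of $\TT=\RR/\ZZ$ with exactly one critical point, which is cubic. The standard examples come from Arnold's family
\begin{equation}\label{arnold}
f_{a,\omega}(x)=x+\omega-\frac{a}{2\pi}\sin 2\pi x ,
\end{equation}
whose members are diffeomorphisms for $0\le a<1$ and critical circle maps for $a=1$.

Let $\An=\TT\times[-1,1]$. The \emph{attractor} of a map $F:\An\to\An$ is
$$\Lambda(F)=\bigcap_{n\ge0}F^n(\An),$$
and it is called \emph{minimal} if every orbit in it is dense in it. A circle map $f$ defines the degenerate map $F_f(x,y)=(f(x),0)$. If $f$ is a diffeomorphism, then small perturbations of $F_f$ have smooth circle attractors, by normal hyperbolicity. This argument fails when $f$ is critical. E.~Pujals asked (see \cite[\S1.1]{GY}) whether the perturbations then exhibit \emph{critical circles}: attractors which are topological circles, with dynamics conjugate to an irrational rotation topologically but not smoothly. His test case was the dissipative Arnold family
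\begin{equation}\label{pujals}
(x,y)\mapsto\big(f_{a,\omega}(x)+y,\ b\,(f_{a,\omega}(x)-x+y)\big),
\end{equation}
with a small Jacobian $b$. Among the maps with a given rotation number, critical circles were expected to have codimension one and to bound the set of smooth circles.

Gaidashev and Yampolsky \cite{GY} approached the question by extending renormalization to two-dimensional analytic pairs. For a rotation number with a periodic continued fraction, they obtained critical attractors on a stable manifold of codimension at most three. (In \cite{Ya} their construction is described as covering bounded type.) The neighborhood in which it works depends on the combinatorics, and an application to a given family requires transversality to the stable manifold. Gaidashev and Lilja \cite{GL} proved universality and non-rigidity for these attractors. Related methods give Herman rings of bounded type in two dimensions \cite{Ya,GoY}.

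Less is known about general rotation numbers. Kong, Massetti and Wang \cite[Proposition 6.3]{KMW} construct analytic dissipative twist maps with a Lipschitz, non-$C^1$ invariant graph of any prescribed irrational rotation number. Zhang and Zhou \cite{ZZ} estimate the threshold at which invariant graphs of dissipative standard maps break down. An attracting circle need not be minimal, even if it has no periodic points: Hall \cite{Ha} found a $C^\infty$ example with Denjoy dynamics.

We confirm the expected picture for all irrational rotation numbers at once. There is $b_0>0$ such that, for $0<|b|<b_0$ and every irrational $\rho\in(0,1)$, the parameters $(a,\omega)$, $a\ge0$, at which (\ref{pujals}) has a minimal attractor with rotation number $\rho$ form a simple arc. At one endpoint the attractor is a critical circle, and it is not a $C^1$ curve. At all other points of the arc it is a normally attracting $C^\infty$ circle. The critical endpoints for different $\rho$ lie on a single $C^1$ curve. Moreover, a map of the family without periodic orbits has a minimal attractor, so Hall's phenomenon does not occur. This is Corollary~\ref{cor:pujals}. It follows from our main result, Theorem~\ref{th:main}, which classifies the minimal attractors of arbitrary small, finitely smooth perturbations, invertible or not.

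The proof does not use renormalization. We look for a circle map $G$ and maps $\pi:\An\to\TT$, $\Psi:\TT\to\An$ such that
$$\pi\circ F\approx G\circ\pi,\qquad F^m\approx\Psi\circ\pi .$$
This is an approximate version of Williams' shift equivalence \cite{Wi}. We improve it by a Newton scheme with smoothing, in the manner of Moser \cite{Mo}. Each step raises the error to the power $4/3$ and triples the lag $m$. As in KAM theory with counterterms, $G$ is one of the unknowns, and it is extended to all parameters by cutoffs. The linearized equation has no small divisors. It only requires subexponential bounds on derivatives of iterates of $G$, and these hold uniformly in the rotation number. A one-dimensional reduction of a different kind, to a continuous map of a real tree, was found by Crovisier and Pujals \cite{CP}.

We do not prove hyperbolicity of a two-dimensional renormalization operator for unbounded type, and we work with maps of the annulus rather than with pairs. We do recover the universal scaling at the critical point, for every irrational rotation number (Corollary~\ref{cor:scaling}). The number of derivatives we use is far from optimal.

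\subsection{Unicritical families}\label{sec:families}
Circle maps have degree one and are identified with their lifts, and similarly for maps to and from $\An$. Differences of such maps are thus periodic functions. For a circle map $G$ and a point $t$ we write $t_i=G^i(t)$.

\begin{defn}
Fix a closed arc $I\subsetneq\TT$. For $K\ge2$, let $\cU(K)$ be the set of $C^3$ circle maps $G$ with $\|G-\id\|_{C^3}\le K$ which satisfy one of the following:
\begin{itemize}
\item $G'\ge1/K$ on $\TT$;
\item $G'\ge1/K$ outside $I$, and $G'''\ge1/K$ on $I$.
\end{itemize}
Let $\cH(K)\subset\cU(K)$ consist of the homeomorphisms without periodic points. A family of circle maps is \emph{unicritical} if it is contained in $\cU(K)$ for some $I$ and $K$.
\end{defn}

A map in $\cU(K)$ is a homeomorphism exactly when $G'\ge0$, and then it is either a diffeomorphism or a critical circle map. A $C^3$-small perturbation of a map in $\cU(K)$ lies in $\cU(2K)$. The family (\ref{arnold}), with $0\le a\le4$ and $\omega$ bounded, is unicritical with $I=\{\cos2\pi x\ge1/5\}$.

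Throughout, we fix an integer $s\ge7$ and put $r=400s$. We consider a unicritical family $f=(f_p)$ and a family of maps $F_p:\An\to\An$, where $p$ ranges over a closed box $P\subset\RR^d$, $d\ge0$. Both families are $C^r$ jointly in all variables, and
$$\|F-F_f\|_{C^r(P\times\An)}\le\eps .$$
It is convenient to extend them to all $p\in\RR^d$. To do so, extend $f$ to a slightly larger box, and precompose with a smooth map of $\RR^d$ into that box which is the identity on $P$. Extend $F-F_f$ by a bounded extension operator. After enlarging $K$ and multiplying $\eps$ by a constant, we may assume that $f_p\in\cU(K)$ for all $p\in\RR^d$, that $\|f-\id\|_{C^r}\le K$, and that $\|F-F_f\|_{C^r}\le\eps$.

\subsection{Classical results}\label{sec:classical}
Besides the elementary theory of rotation numbers \cite[Chapter I]{MS}, we use four theorems.

\begin{itemize}
\item[(A)] (Denjoy; Yoccoz \cite{Yo}.) A $C^3$ circle diffeomorphism or critical circle map without periodic points is topologically conjugate to a rotation.
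\item[(B)] (\cite[Theorem 4.1]{HPS}.) A compact invariant $C^1$ submanifold which is $r$-normally hyperbolic for a $C^r$ diffeomorphism is of class $C^r$.
\item[(C)] (Pujals--Sambarino \cite[Theorem B]{PS}.) Let $X$ be a compact invariant set of a $C^2$ diffeomorphism of a compact surface. Suppose that $X$ has a dominated splitting and that all periodic points in $X$ are hyperbolic saddles. Then $X$ is the union of a hyperbolic set and finitely many periodic simple closed curves.
\item[(D)] (Guarino--Martens--de Melo \cite{GMM}.) Two $C^4$ critical circle maps with the same irrational rotation number are conjugate by a $C^1$ diffeomorphism which matches their critical points.
\end{itemize}
Theorem (C) is needed only for the statement on periodic points in Theorem~\ref{th:main}(1), and (D) only for Corollary~\ref{cor:scaling}. We also use Glaeser's elementary inequality: if $\phi\ge0$ and $|\phi''|\le L$ on $\RR$, then $(\phi')^2\le2L\phi$. In particular, $\sqrt\phi$ is $\sqrt L$-Lipschitz.

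\section{Derivative bounds in one dimension}

The goal of this section is the following estimate.

\begin{thm}\label{th:1d}
For every $K$ and $\alpha>0$ there is $C$ such that, with $M_n=\exp(Cn^\alpha)$, the following holds for all $G\in\cH(K)$, $t\in\TT$ and $n\ge1$:
\begin{itemize}
\item[(a)] $DG^n(t)\le M_n$;
\item[(b)] two visits of an orbit to $\{G'\le1/M_n\}$ are more than $n$ steps apart;
\item[(c)] $DG^n(t)\ge M_n^{-1}\min_{0\le i<n}G'(t_i)$.
\end{itemize}
\end{thm}

For critical maps, estimates of this kind belong to the theory of real \emph{a priori} bounds of Herman and \'Swi\c atek \cite{Sw}. We need uniformity as diffeomorphisms degenerate to critical maps, so we give a direct proof. The device of setting aside the single closest approach to the critical point is taken from \cite{DPU}. For growth bounds for diffeomorphisms, compare \cite{PoS}.

In this section $G\in\cH(K)$, and the constants $c,C>0$ depend only on $K$ unless stated otherwise. For real $x\ge1$ set
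$$U(x)=\sup\{DG^j(t):\ G\in\cH(K),\ t\in\TT,\ 0\le j\le x\},\qquad u(x)=\log U(x).$$
Thus $0\le u(x)\le Cx$.

\subsection{Passing near the critical point}

\begin{lem}\label{lem:local}
Let $0<\eta<1/K$.
\begin{itemize}
\item[(i)] The set $\{G'\le\eta\}$ is empty or an arc of length at most $\sqrt{8K\eta}$.
\item[(ii)] The variation of $\log\max(G',\eta)$ over $\TT$ is at most $C+2\log(1/\eta)$.
\item[(iii)] If $J$ is an interval with $|J|\le1$, then $|G(J)|\ge c\,|J|\sup_JG'$.
\item[(iv)] There is $c_0\in(0,1/K)$ such that two visits of an orbit to $\{G'\le c_0/U(x)\}$ are more than $x$ steps apart.
\end{itemize}
\end{lem}

\begin{proof}
Either $G'\ge1/K$ everywhere, or this holds outside $I$ and $G'$ is uniformly convex on $I$. This gives (i) and (ii).

By Glaeser's inequality, $\sqrt{G'}$ is $\sqrt K$-Lipschitz. So if $\sup_JG'\ge4K|J|^2$, then $G'\ge\frac14\sup_JG'$ on all of $J$. In any case, (i) shows that $G'\ge c|J|^2$ on at least half of $J$. Together these prove (iii).

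Suppose that $G'(t)\le\eta$ and $G'(t_j)\le\eta$, where $1\le j\le x$. Let $J$ be the arc of radius $2\sqrt{8K\eta}$ centered at $t$. Then $G'\le C\eta$ on $J$, and $t_j$ lies in the middle half of $J$. If $C\eta\,U(x)\le1/2$, then $G^j(J)\subset J$, and $G$ has a periodic point. This proves (iv).
\end{proof}

\subsection{Displacement along an orbit}
The next lemma takes care of large partial quotients.

\begin{lem}\label{lem:displ}
Let $H:\RR\to\RR$ be increasing, with $|H''|\le L$. Suppose that $\Delta(x)=|H(x)-x|$ satisfies $0<\Delta<1$. Then for all $x$ and all $k\ge1$,
$$\left|\log\frac{\Delta(H^k(x))}{\Delta(x)}\right|\le2\log(1+4k\sqrt L).$$
\end{lem}

\begin{proof}
We may assume that $H>\id$. Put $d=\Delta(x)$ and $d'=\Delta(H(x))$. Since $\Delta^{-1/2}>1$, it suffices to show that $|d'^{-1/2}-d^{-1/2}|\le4\sqrt L$. The function $\sqrt\Delta$ is $\sqrt L$-Lipschitz.

If $d\le1/(4L)$, then $|\sqrt{d'}-\sqrt d|\le\sqrt L\,d\le\sqrt d/2$, and the claim follows. Otherwise, the point $y=H(x)-1/(4L)$ lies to the right of $x$. Then $H(y)\ge H(x)$, so $\Delta(y)\ge1/(4L)$, and
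$$\sqrt{d'}\ge\sqrt{\Delta(y)}-\frac{\sqrt L}{4L}\ge\frac1{4\sqrt L}.$$
In this case both $d^{-1/2}$ and $d'^{-1/2}$ lie in $(0,4\sqrt L]$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:1d}}
Choose integers $B\ge A\ge2$ with $4A^{-\alpha}\le1/3$ and $2AB^{-\alpha}\le1/3$. Let $n\ge B$. Let $\mathsf p/q$ be the last convergent of the rotation number of $G$ with $q\le n/A$, and let $N$ be the largest multiple of $q$ not exceeding $n$.

Let $J_0$ be the interval with endpoints $t$ and $G^q(t)-\mathsf p$, and let $J_i=G^i(J_0)$. If $q^+>n/A$ is the next denominator, then any $q^+$ consecutive intervals $J_i$ have disjoint interiors in $\TT$. Hence the interiors of $J_0,\dots,J_{N-1}$ cover each point at most $A$ times.

The map $H=G^q-\mathsf p$ satisfies $|H''|\le Kq\,U(q)^3$. By Lemma~\ref{lem:displ},
\begin{equation}\label{ratio}
\big|\log(|J_N|/|J_0|)\big|\le3u(n/A)+3\log n+C .
\end{equation}
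Choose $\xi_i\in J_i$ with $G'(\xi_i)=|J_{i+1}|/|J_i|$. Then
\begin{equation}\label{dist}
\log DG^N(t)=\log\frac{|J_N|}{|J_0|}+\sum_{i<N}\big(\log G'(t_i)-\log G'(\xi_i)\big).
\end{equation}
Put $\eta=c_0/U(n/B)$, and call an index $i<N$ \emph{deep} if $G'(t_i)\le\eta$. By Lemma~\ref{lem:local}(iv), there are at most $B$ deep indices. By (iii), the term of a deep index lies between $\log G'(t_i)-C$ and $C$. For any other index, (iii) shows that both $G'(t_i)$ and $G'(\xi_i)$ are at least $c\eta$. By (ii), the absolute values of these other terms add up to at most $A(C+2u(n/B))$.

Since $n-N<n/A$, we conclude that
$$u(n)\le4u(n/A)+2A\,u(n/B)+C(A+B+\log n).$$
By the choice of $A$ and $B$, induction gives $u(n)\le Cn^\alpha$, where from now on $C$ depends also on $\alpha$. This proves (a), and (b) follows from Lemma~\ref{lem:local}(iv).

To prove (c), let $\ell(x)\ge0$ be the least number such that
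$$DG^j(t)\ge e^{-\ell(x)}\min_{i<j}G'(t_i)\quad\text{for all }G,\ t\text{ and }1\le j\le x.$$
It is finite by (b). Let $S$ consist of the deep indices, together with an index minimizing $G'(t_i)$ over $N\le i<n$ if $N<n$. By (\ref{ratio}) and (\ref{dist}),
$$\log DG^n(t)\ge-Cn^\alpha-\ell(n/A)+\sum_{i\in S}\log G'(t_i).$$
The sum has at most $B+1$ terms. By (b), all but one of them are at least $-Cn^\alpha$. Therefore $\ell(n)\le\ell(n/A)+Cn^\alpha$, and so $\ell(n)\le Cn^\alpha$ with a larger $C$. \qed

\section{Reducing dissipative two-dimensional maps to circle maps}

Let $f$ and $F$ be as in \S\ref{sec:families}. Put $\cH=\cH(4K)$, $\kappa=1/(40s)$, and
$$m_k=3^k,\qquad\delta_k=\eps^{(4/3)^k},\qquad\sigma_k=\delta_k^{\kappa}.$$
Families are composed at a fixed $p$. In this section, $D$ denotes differentiation in all variables, and a family of maps $\phi$ is regarded as the single map $(p,z)\mapsto(p,\phi_p(z))$. A prime denotes the derivative along the circle. We will prove the following.

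\begin{thm}\label{th:scheme}
There is $C_1$ such that, if $\eps$ is small enough, there exist $C^r$ families of circle maps $G_k$, $k\ge0$, defined for all $p\in\RR^d$, with the following properties. Put
$$d_k(p)=\dist_{C^1(\TT)}(G_{k,p},\cH),\qquad Q_0=\RR^d,\qquad Q_{k+1}=\{p:\ d_k(p)<\sigma_k\}.$$
Then $Q_{k+1}\subset Q_k$, and over $Q_k$ there are $C^r$ families of degree one maps $\pi_k:\An\to\TT$ and $\Psi_k:\TT\to\An$ such that:
\begin{itemize}
\item[(I)] $|\pi_k\circ F-G_k\circ\pi_k|\le\delta_k$ and $|F^{m_k}-\Psi_k\circ\pi_k|\le\delta_k$.
\item[(II)] $\|D\pi_k\|,\|D\Psi_k\|\le\exp(C_1m_k^{1/4})$, and $\|DF^j\|\le\exp(3C_1m_k^{1/4})$ for $j\le m_k$. Also $\|D^i\pi_k\|,\|D^i\Psi_k\|\le\sigma_k^{1-i}$ for $2\le i\le r$.
\item[(III)] $\|D^i(G_{k+1}-G_k)\|\le\delta_k^{11/12}\sigma_{k+1}^{-i}$ for $0\le i\le r$. Over $Q_{k+1}$,
$$|\pi_{k+1}-\pi_k\circ F^{m_k}|\le\delta_k^{11/12},\qquad|\Psi_{k+1}-\Psi_k\circ G_{k+1}^{m_k}|\le\delta_k^{11/12}.$$
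\end{itemize}
The initial data are $G_0=f$, $\pi_0(x,y)=x$ and $\Psi_0(t)=(f(t),0)$.
\end{thm}

The initial data satisfy (I) and (II) if $C_1$ is large and $\eps$ is small. As far as it has been established, (III) implies that
\begin{equation}\label{Gk}
\|G_j-G_k\|_{C^s}\le\delta_k^{1/2}\quad(j\ge k),\qquad\|D^iG_k\|\le C\sigma_k^{1-i}\quad(1\le i\le r).
\end{equation}
In particular, $G_{k,p}\in\cU(2K)$, and $d_k$ is Lipschitz uniformly in $k$. Also, (III) keeps the second coordinate of $\Psi_k$ in $[-1/2,1/2]$.

\subsection{Some function classes}
We fix $k$ and drop it from the notation. The letter $\Theta$ stands for any quantity $\exp(Cm^{1/4})$, where $C$ is independent of $k$ and $\eps$, and may change from line to line. Because $3^{1/4}<4/3$, for every fixed $\gamma>0$ we have
\begin{equation}\label{theta}
\Theta\le\delta^{-\gamma}\quad\text{for all }k,\text{ provided that }\eps\text{ is small enough}.
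\end{equation}
We will use (\ref{theta}) without comment.

Call a function $\phi$ \emph{$\sigma$-tame} if $\|D^i\phi\|\le\Theta\sigma^{-i}$ for $0\le i\le r-1$. Call a map \emph{$\sigma$-regular} if its differential is $\sigma$-tame.

\begin{lem}\label{lem:calc}
\begin{itemize}
\item[(i)] Tame functions are closed under sums of at most $\Theta$ terms, products of two factors, and precomposition with a regular map. A composition of two regular maps is regular. The reciprocal of a tame function $\phi$ is tame where $|\phi|\ge1/\Theta$. A local inverse of a regular circle map $\psi$ is regular where $\psi'\ge1/\Theta$.
\item[(ii)] If $\Phi$ is regular and $\|D\Phi^j\|\le\Theta$ for all $j\le n$, where $n\le3m$, then $\Phi^n$ is regular.
\item[(iii)] If $|\phi|\le\mu\le1$ and $\|D^2\phi\|\le\Theta/\sigma$, then $\|D\phi\|\le\Theta(\mu/\sigma)^{1/2}$. For derivatives in $p$, this holds at distance more than $(\mu\sigma)^{1/2}$ from the boundary of the parameter domain.
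\end{itemize}
\end{lem}

\begin{proof}
Dilate all coordinates by $1/\sigma$. A tame function then has derivatives of orders $0,\dots,r-1$ bounded by $\Theta$, and a regular map has derivatives of orders $1,\dots,r$ bounded by $\Theta$. Now (i) is the chain rule. For (ii), $D^i\Phi^n$ is a sum of at most $Cn^{i-1}$ terms. Each is a product of boundedly many derivatives of $\Phi$ and differentials of iterates $\Phi^j$, $j\le n$. Part (iii) is Taylor's formula with step $(\mu\sigma)^{1/2}$.
\end{proof}

Next we transfer Theorem~\ref{th:1d} to maps close to $\cH$. Apply that theorem to $\cH$ with $\alpha=1/4$, and put $M=M_{3m}$ and $\eta=1/(4M)$.

\begin{lem}\label{lem:pert}
There is $C_0$, independent of $C_1$, with the following property. Let $G$ be a family with $\|G-\id\|_{C^2}\le2K$, and suppose that $\dist_{C^1}(G_p,\cH)\le\sigma^{1/2}$. Then at the parameter $p$, for $1\le n\le3m$:
\begin{itemize}
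\item[(a)] $\|DG^n\|\le\exp(C_0m^{1/4})$;
\item[(b)] two visits of an orbit to $\{G'\le2\eta\}$ are more than $3m$ steps apart;
\item[(c)] if $G'(t_i)\ge\lambda>0$ for $0\le i<n$, then $(G^n)'(t)\ge\lambda\exp(-C_0m^{1/4})$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $\hat G\in\cH$ within $2\sigma^{1/2}$ of $G_p$. By Theorem~\ref{th:1d}(a), $|G^i-\hat G^i|\le6mM\sigma^{1/2}$ for $i\le3m$. Hence
$$|G'\circ G^i-\hat G'\circ\hat G^i|\le\eta/(100m).$$
So (b) follows from Theorem~\ref{th:1d}(b). Along an orbit segment of length at most $3m$ on which $G'>2\eta$, the products of $G'$ and of $\hat G'$ agree up to a factor of $2$. The product of $G'$ therefore lies in $[\eta/(2M),2M]$. By (b), a general segment consists of at most two such segments and at most one further point. This gives (c), and also the bound on $(G^n)'$. The derivative of $G^n$ in $p$ is a sum of $n$ terms, each bounded by a constant times $\max_{j<n}\|(G^j)'\|$.
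\end{proof}

We now fix $C_1$ so that, in addition, $C_1(3^{1/4}-1)\ge C_0+1$.

\subsection{The linearized equation}
Suppose that the data of stage $k$ have been constructed, and write $Q(j)=\{d_k<j\sigma\}$. Then $Q(4)\subset Q_k$. Indeed, for $k\ge1$ and $p\in Q(4)$, (\ref{Gk}) gives $d_{k-1}(p)<4\sigma_k+\delta_{k-1}^{1/2}<\sigma_{k-1}$. The distance from $Q(j)$ to the complement of $Q(j+1)$ is at least a constant times $\sigma$.

By Lemmas~\ref{lem:calc} and~\ref{lem:pert}, the maps $\pi$, $\Psi$, $F^j$ and $G^j$, $j\le3m$, are $\sigma$-regular over $Q(4)$.

\begin{prop}\label{prop:linear}
Let $e$ be a $\sigma$-tame function on $Q(4)\times\TT$ with $|e|\le\delta$. Then there are $\sigma$-tame functions $w$ and $g$ on $Q(4)\times\TT$, with $|w|,|g|\le\Theta\delta$, such that
\begin{equation}\label{linear}
e+w\circ G-(G'\circ G^m)\cdot w=g\circ G^m .
\end{equation}
\end{prop}

If $G^m$ had a regular inverse, we could take $w=0$. The role of $w$ is to move the error along the orbit until its passage near the critical point falls at time $m$, where it no longer obstructs inverting $G^m$. The details are in Appendix~\ref{app}.

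\subsection{Proof of Theorem~\ref{th:scheme}}
Put
$$\beta=\pi\circ F-G\circ\pi,\qquad E=F^m-\Psi\circ\pi .$$
These functions are $\sigma$-regular and bounded by $\delta$, and hence $\sigma$-tame. By Lemma~\ref{lem:calc}(iii), their Lipschitz constants on $\An$ are at most $\Theta(\delta/\sigma)^{1/2}$. Since $|F^m-\Psi\circ\pi|\le\delta$, we get
\begin{equation}\label{quad}
\beta\circ F^m=\beta\circ\Psi\circ\pi+O(\delta^{7/5}),\qquad E\circ F^m=E\circ\Psi\circ\pi+O(\delta^{7/5}).
\end{equation}
Iterating the first inequality in (I) gives
\begin{equation}\label{iter}
\pi\circ F^j=G^j\circ\pi+O(\Theta\delta),\qquad j\le2m .
\end{equation}

\subsubsection*{The corrections}
Let $w$ and $g$ solve (\ref{linear}) with $e=\beta\circ\Psi$. Put
$$v=E\circ\Psi-(\Psi'\circ G^m)\cdot w .$$
The functions $w,g,v$ are $\sigma$-tame and bounded by $\Theta\delta$.

Let $\tau=\sigma^{7/6}$. Convolve $w,g,v$, in all variables, with a smooth kernel of scale $\tau$ which has integral one and vanishing moments of orders $1,\dots,r-2$. The resulting functions $\bar w,\bar g,\bar v$ are defined over $Q(3)$, and
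\begin{equation}\label{smooth}
|\bar w-w|\le\Theta(\tau/\sigma)^{r-1}\le\delta^{3/2},\qquad\|D^i\bar w\|\le\Theta\delta\tau^{-i}\quad(0\le i\le r).
\end{equation}
The same bounds hold for $\bar g$ and $\bar v$. Here we used $\kappa(r-1)/6>8/5$.

Choose a function $\varphi(p)$, supported in $Q(3)$ and equal to $1$ on $Q(2)$, with $\|D^i\varphi\|\le C\sigma^{-i}$. Define $\tl G$ for all $p$, and $\tl\pi$, $\tl\Psi$ over $Q(2)$, by
$$\tl G=G+\varphi\,\bar g,\qquad\tl\pi=\pi\circ F^m+\bar w\circ\pi,\qquad\tl\Psi=\Psi\circ\tl G^m+\bar v .$$
These are the data of stage $k+1$, and (III) follows from (\ref{smooth}). Note that Lemma~\ref{lem:pert} applies to $\tl G$ over $Q(2)$.

\subsubsection*{Verification of (I)}
We work over $Q(2)$. Write $Y=\pi\circ F^m$, so that $Y=G^m\circ\pi+O(\Theta\delta)$. By (\ref{quad}) and (\ref{smooth}),
\begin{align*}
\tl\pi\circ F&=G\circ Y+\beta\circ F^m+\bar w\circ(G\circ\pi+\beta)\\
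&=G\circ Y+(e+w\circ G)\circ\pi+O(\delta^{7/5}),\\
\tl G\circ\tl\pi&=G\circ(Y+\bar w\circ\pi)+\bar g\circ(Y+\bar w\circ\pi)\\
&=G\circ Y+\big((G'\circ G^m)\cdot w+g\circ G^m\big)\circ\pi+O(\delta^{7/5}).
\end{align*}
By (\ref{linear}), it follows that
\begin{equation}\label{new1}
\tl\pi\circ F=\tl G\circ\tl\pi+O(\delta^{7/5}).
\end{equation}
In the same way,
$$F^{2m}=\Psi\circ(\tl\pi-\bar w\circ\pi)+E\circ F^m=\Psi\circ\tl\pi+\bar v\circ\pi+O(\delta^{7/5}).$$
Compose this with $F^m$ on the right. By (\ref{new1}), $\tl\pi\circ F^m=\tl G^m\circ\tl\pi+O(\Theta\delta^{7/5})$. Since $Y=\tl\pi+O(\Theta\delta)$, we also have $\bar v\circ Y=\bar v\circ\tl\pi+O(\Theta\delta^2/\tau)$. Therefore
$$F^{3m}=\tl\Psi\circ\tl\pi+O(\Theta\delta^{7/5}).$$
Both new errors are smaller than $\delta^{4/3}=\delta_{k+1}$.

\subsubsection*{Verification of (II)}
The maps $\tl G$, $\tl\pi$ and $\tl\Psi$ are $\tau$-regular over $Q(2)$. Since $\Theta\sigma_{k+1}/\tau\le1$, this gives the bounds on the derivatives of order $i\ge2$.

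The first derivatives need more care, because the constant $C_1$ must be preserved. By (\ref{iter}) and (I), the differences
$$\tl\pi-G^m\circ\pi,\qquad\tl\Psi-\Psi\circ\tl G^m,\qquad F^j-\Psi\circ G^{j-m}\circ\pi\quad(m<j\le3m)$$
are $O(\Theta\delta)$. They are also $\tau$-regular. By Lemma~\ref{lem:calc}(iii), their differentials have norm at most $1$ over $Q(1)=Q_{k+1}$. Lemma~\ref{lem:pert}(a) now gives
$$\|D\tl\pi\|,\ \|D\tl\Psi\|\le e^{(C_0+C_1)m^{1/4}}+1\le e^{C_1(3m)^{1/4}}$$
and
$$\|DF^j\|\le e^{(C_0+2C_1)m^{1/4}}+1\le e^{3C_1m^{1/4}}\quad(m<j\le3m).$$
This completes the induction. \qed

\section{Critical attractors of dissipative maps}

We can now state and prove the main result. By an \emph{embedding} we mean an injective map with nowhere vanishing Jacobian.

\begin{thm}\label{th:main}
Let $s\ge7$ and $r=400s$, and let $f_p$, $p\in P$, be a $C^r$ unicritical family. There are $\eps_0,C>0$ such that the following holds. Let $F_p:\An\to\An$ be a $C^r$ family with $\|F-F_f\|_{C^r(P\times\An)}\le\eps\le\eps_0$. Then there is a $C^s$ unicritical family $G_p$, with $\|G-f\|_{C^s(P\times\TT)}\le C\eps^{1/2}$, such that for every $p\in P$:
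\begin{enumerate}
\item The attractor $\Lambda=\Lambda(F_p)$ is minimal if and only if $G_p$ is a homeomorphism without periodic points. If $F_p$ is an embedding, this holds if and only if $F_p$ has no periodic points.
\end{enumerate}
Suppose that $\Lambda$ is minimal. Then:
\begin{enumerate}\setcounter{enumi}{1}
\item $\Lambda$ is an essential Jordan curve, and there is a homeomorphism $Z:\TT\to\Lambda$ with $F_p\circ Z=Z\circ G_p$. In particular, $F_p|_\Lambda$ is topologically conjugate to the irrational rotation by $\rho(G_p)$.
\item If $G_p$ is a diffeomorphism, then $Z$ is a $C^1$ embedding. If also $\det DF_p\ne0$ on $\Lambda$, then $\Lambda$ is a normally attracting $C^r$ curve.
\item Otherwise $G_p$ is a critical circle map, and $F_p|_\Lambda$ is not conjugate to a rotation by any bi-Lipschitz map. If $\det DF_p\ne0$ on $\Lambda$, then $\Lambda$ is not a $C^1$ curve. Nevertheless, $Z$ has a nonzero derivative at the critical point of $G_p$.
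\end{enumerate}
\end{thm}

We take $G=\lim G_k$. By (\ref{Gk}), the limit exists in $C^s$, we have $\|G-G_k\|_{C^s}\le\delta_k^{1/2}$, and $G_p\in\cU(2K)$. Put $Q_\infty=\bigcap_kQ_k$. If $G_p$ is a homeomorphism without periodic points, then $d_k(p)\le\delta_k^{1/2}<\sigma_k$ for all $k$, so $p\in Q_\infty$. Conversely, if $p\in Q_\infty$, then $G_p$ is a $C^1$ limit of maps in $\cH$, and so it is a homeomorphism.

From now on $p$ is fixed, and derivatives are taken in the phase variables only. If $p\in Q_k$, then
\begin{equation}\label{onto}
\pi_k(\Lambda)=\TT .
\end{equation}
Indeed, each of the nested compact sets $F^n(\An)$ contains a loop of degree one. In particular, $\Lambda$ is infinite, so it cannot be minimal if $F$ has a periodic point.

\subsection{Construction of the conjugacy}\label{sec:conj}
Let $p\in Q_\infty$. Let $\hat\Lambda$ be the compact space of full orbits $\hat z=(z_n)_{n\in\ZZ}$ of $F$, and let $S$ be the shift on it. The map $\hat z\mapsto z_0$ sends $\hat\Lambda$ onto $\Lambda$.

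Put $l_k=m_0+\dots+m_{k-1}$, so that $0\le l_k<m_k$. By (III), the functions $\hat z\mapsto\pi_k(z_{-l_k})$ converge uniformly to a continuous map $h:\hat\Lambda\to\TT$, and
\begin{equation}\label{h}
|h(\hat z)-\pi_k(z_{-l_k})|\le\delta_k^{9/10}.
\end{equation}
By (I), $h\circ S=G\circ h$. By (\ref{onto}), $h$ is onto.

Define $Z_k=\Psi_k\circ G^{l_k-m_k}$. Applying (I), and then (\ref{h}) to $S^{l_k-m_k}\hat z$, we find
$$z_0=\Psi_k(\pi_k(z_{-m_k}))+O(\delta_k)=Z_k(h(\hat z))+O(\Theta\delta_k^{9/10}).$$
Hence the maps $Z_k$ converge uniformly to a continuous map $Z$ with $Z(h(\hat z))=z_0$. It follows that $Z(\TT)=\Lambda$ and $F\circ Z=Z\circ G$, and that
\begin{equation}\label{Z}
|Z-Z_k|\le\delta_k^{4/5},\qquad|\pi_k\circ Z-G^{l_k}|\le\delta_k^{9/10}.
\end{equation}
Since $Z_0=(f\circ G^{-1},0)$, the map $Z$ is uniformly close to $t\mapsto(t,0)$. So it has degree one, and $F\circ Z=Z\circ G$ holds for the lifts as well.

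If $G$ has a periodic point, then so does $F$, and $\Lambda$ is not minimal. Suppose that $G$ has none. By (A), $G$ is conjugate to an irrational rotation. If $Z(t)=Z(t')$, then $Z(G^n(t))=Z(G^n(t'))$ for all $n\ge0$. By (\ref{Z}), the distance between $G^n(t)$ and $G^n(t')$ is then at most $2\delta_k^{9/10}$ for all $n\ge l_k$. Two distinct orbits of a rotation cannot be asymptotic, so $t=t'$. Thus $Z$ is a homeomorphism onto $\Lambda$, and $\Lambda$ is minimal.

This proves (1) and (2) for $p\in Q_\infty$. The other parameters are treated in \S\ref{sec:other}.

\subsection{Smooth and critical circles}
Here we assume that $G\in\cH$.

\begin{lem}\label{lem:nh}
If $\Lambda$ is a $C^1$ curve and $\det DF\ne0$ on $\Lambda$, then $\Lambda$ is normally attracting and of class $C^r$.
\end{lem}

\begin{proof}
The map $F$ is a diffeomorphism near $\Lambda$, and $F|_\Lambda$ is a uniquely ergodic $C^1$ circle diffeomorphism. So $\frac1n\log\|D(F|_\Lambda)^n\|$ converges uniformly to a constant. This constant is zero, because $F^n(\Lambda)=\Lambda$ has fixed length. Since $|\det DF|\le C\eps<1$, the normal bundle is contracted at an exponential rate. Thus $\Lambda$ is $r$-normally attracting, and (B) applies.
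\end{proof}

\begin{proof}[Proof of (3)]
Let $G$ be a diffeomorphism, and let $C_p$ denote constants depending on $p$. By Theorem~\ref{th:1d}, the first two derivatives of $G^{n}$, $|n|\le3m_k$, are bounded by $C_p\Theta$. Hence $|Z_k''|\le C_p\Theta/\sigma_k$. Interpolating between this bound and (\ref{Z}), we see that $Z\in C^1$ and $|Z'-Z_k'|\le C_p\delta_k^{1/3}$.

Similarly, $\pi_k\circ Z_k-G^{l_k}=O(\Theta\delta_k^{4/5})$, so its derivative is at most $C_p\delta_k^{1/3}$. Since $(G^{l_k})'\ge1/(C_p\Theta)$ and $\|D\pi_k\|\le\Theta$, we get $|Z_k'|\ge1/(C_p\Theta)$ for large $k$. This exceeds $C_p\delta_k^{1/3}$ for large $k$, so $Z'$ does not vanish. The remaining assertion follows from Lemma~\ref{lem:nh}.
\end{proof}

\begin{proof}[Proof of (4)]
Let $c$ be the critical point of $G$. Consider
$$z=Z(G^{-l_k}(c)),\qquad z'=Z(G^{-l_k}(c+\delta_k^{1/3})).$$
By (\ref{Z}), $\pi_k(z)$ and $\pi_k(z')$ are at least $\delta_k^{1/3}/2$ apart. So $|z-z'|\ge\delta_k^{1/3}/\Theta$. On the other hand, $G(c+\delta_k^{1/3})-G(c)=O(\delta_k)$, so $\pi_k(F(z))$ and $\pi_k(F(z'))$ are $O(\delta_k^{9/10})$ apart. By (I),
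$$|F^{m_k+1}(z)-F^{m_k+1}(z')|\le\Theta\delta_k^{9/10}.$$
Consequently,
\begin{equation}\label{lip}
\operatorname{Lip}\big((F|_\Lambda)^{-(m_k+1)}\big)\ge\delta_k^{-1/2}\quad\text{for all }k.
\end{equation}
This rules out a bi-Lipschitz conjugacy to a rotation.

Suppose that $\Lambda$ is a $C^1$ curve and $\det DF\ne0$ on it. By Lemma~\ref{lem:nh}, $F|_\Lambda$ is smoothly conjugate to a diffeomorphism in $\cH(K')$ for some $K'$. By Theorem~\ref{th:1d}(c), the left side of (\ref{lip}) is then at most $\exp(C_p3^{k/4})$. The right side grows like the exponential of $(4/3)^k$, which is a contradiction.

It remains to differentiate $Z$ at $c$. Since $G'(c)=0$, parts (b) and (c) of Theorem~\ref{th:1d} give $(G^n)'(G^{-n}(c))\ge M_n^{-2}$. Also $|(G^n)''|\le\Theta$ for $n\le3m_k$. So the maps $G^{-n}$, $n\le3m_k$, have their first two derivatives bounded by $\Theta$ on an interval of radius $1/\Theta$ about $c$. On this interval $|Z_k''|,|Z_{k+1}''|\le\Theta/\sigma_{k+1}$. Interpolation with (\ref{Z}) gives
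$$|Z_{k+1}'(c)-Z_k'(c)|\le\delta_k^{1/3}.$$
Moreover, $Z_0'(c)=(1,0)+O(\eps^{1/2})$, because $G'(G^{-1}(c))\ge1/M_1$. Hence $Z_k'(c)$ converges to a vector $V\ne0$. For $\delta_k^{1/2}\le|t-c|\le\delta_{k-1}^{1/2}=\delta_k^{3/8}$ we obtain
$$\frac{|Z(t)-Z(c)-(t-c)V|}{|t-c|}\le2\delta_k^{3/10}+2\delta_k^{1/3}+\Theta\delta_k^{3/8}/\sigma_{k+1}.$$
The right side tends to zero, so $Z'(c)=V$.
\end{proof}

\subsection{The remaining parameters}\label{sec:other}
The following proposition completes the proof of Theorem~\ref{th:main}.

\begin{prop}
If $p\notin Q_\infty$, then $\Lambda$ is not minimal. If in addition $F$ is an embedding, then it has a periodic point.
\end{prop}

\begin{proof}
Take $k$ with $p\in Q_k\setminus Q_{k+1}$, and drop the index. Thus in this proof $G$ means $G_k$, and $\dist_{C^1}(G,\cH)\ge\sigma$. If $k\ge1$, this distance is at most $2\sigma_{k-1}\le\sigma^{1/2}$, so Lemma~\ref{lem:pert} applies. If $k=0$, then $m=1$, and parts (a) and (c) of that lemma are trivial for $n\le m$. In both cases (\ref{iter}) holds for $j\le m$.

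It follows that $\pi\circ\Psi\circ\pi=G^m\circ\pi+O(\Theta\delta)$. Since $\pi$ is onto, interpolation gives
\begin{equation}\label{piPsi}
\pi\circ\Psi=G^m+O(\Theta\delta),\qquad(\pi\circ\Psi)'=(G^m)'+O(\delta^{2/5}).
\end{equation}
As before, $E=F^m-\Psi\circ\pi$ satisfies $|E|\le\delta$ and $\|DE\|\le\delta^{2/5}$. Let $\mathbb B\subset\RR^2$ be the closed disk of radius $\delta$ about the origin.

\smallskip
\noindent\emph{Case 1: $\min G'\ge-\sigma^2$.}
The map $G^\flat=(G+2\sigma^2\id)/(1+2\sigma^2)$ is a diffeomorphism, and it is $O(\sigma^2)$-close to $G$ in $C^3$. For $|\omega|\le\sigma/2$, the map $G^\flat+\omega$ lies in $\cU(4K)$ and is less than $\sigma$ away from $G$. So it has periodic points. By continuity, all these maps have the same rotation number $\mathsf p/q$.

Choose periodic points $o^\pm$ of $G^\flat\pm\sigma/2$, with lifts $o^-\le o^+$. Let $N\ge m$ be a multiple of $q$. For $(t,\zeta)\in[o^-,o^+]\times\mathbb B$, put $z=\Psi(t)+\zeta$ and
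$$t'=\pi(F^{N-m}(z))-N\mathsf p/q,\qquad\zeta'=E(F^{N-m}(z)).$$
In the sequence
$$t,\ G(t),\ \dots,\ G^{m-1}(t),\ \pi(z),\ \pi(F(z)),\ \dots,\ \pi(F^{N-m}(z)),$$
each term is within $\sigma/2$ of the $G^\flat$-image of the preceding one, by (I) and (\ref{piPsi}). Comparison with the orbits of $o^\pm$ shows that $t'\in[o^-,o^+]$. By Brouwer's theorem, the map $(t,\zeta)\mapsto(t',\zeta')$ has a fixed point. For this point,
$$F^N(z)=\Psi(t+N\mathsf p/q)+\zeta=z+(N\mathsf p/q,0).$$
So $F$ has a periodic point, and both assertions follow.

\smallskip
\noindent\emph{Case 2: $\min G'<-\sigma^2$.}
Put $\lambda=\sigma^5$. The set $\{G'<\lambda\}$ is an interval $(x_1,x_2)\subset I$. It contains a subinterval of length comparable to $\sigma^2$ on which $G'\le-\sigma^2/2$. Hence $G(x_2)<G(x_1)$, and $G([x_2,x_1+1])$ has length greater than $1$. In other words, every point has a preimage at which $G'\ge\lambda$. Note also that, by Lemma~\ref{lem:pert}(c),
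\begin{equation}\label{gamma}
(G^m)'(t)\ge\sigma^6\quad\text{whenever }G'(t_i)\ge\lambda/4\text{ for }0\le i<m.
\end{equation}

Define a self-map of $\TT\times\mathbb B$ by
$$\Phi(t,\zeta)=(\Phi_1,\Phi_2)=\big(\pi(\Psi(t)+\zeta),\ E(\Psi(t)+\zeta)\big).$$
The map $(t,\zeta)\mapsto\Psi(t)+\zeta$ semiconjugates $\Phi$ to $F^m$. By (\ref{piPsi}),
$$|\Phi_1-G^m|\le\Theta\delta,\quad|\partial_t\Phi_1-(G^m)'|\le\delta^{1/3},\quad\|\partial_\zeta\Phi_1\|\le\Theta,\quad\|D\Phi_2\|\le\delta^{1/3}.$$

Call a graph $\{t=\phi(\zeta)\}$ over $\mathbb B$ \emph{vertical} if $\operatorname{Lip}\phi\le\sigma^{-7}$. Given such a graph, choose $t^*$ with $G^m(t^*)=\phi(0)$ and $G'(t^*_i)\ge\lambda$ for $i<m$. For $t\in J=[t^*-\sigma^6,t^*+\sigma^6]$ we have $G'(t_i)\ge\lambda/2$ for $i<m$. Consider the function $\Phi_1-\phi\circ\Phi_2$ on $J\times\mathbb B$. By (\ref{gamma}), it increases in $t$ with slope at least $\sigma^6/2$. It is $\Theta$-Lipschitz in $\zeta$, and it is $O(\sigma^{-7}\delta)$ at $t=t^*$. Therefore its zero set is a vertical graph in $J\times\mathbb B$, which $\Phi$ maps into the given one.

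Repeating this pullback, we get arbitrarily long orbit segments of $\Phi$ along which $G'(t_i)\ge\lambda/2$ for $i<m$. By (\ref{iter}), they yield arbitrarily long orbit segments of $F$ in the closed set $\{G'\circ\pi\ge\lambda/3\}$. So the union $X$ of the full orbits contained in this set is non-empty, compact and invariant. By (\ref{onto}), $X\ne\Lambda$. Hence $\Lambda$ is not minimal.

Now suppose that $F$ is an embedding without periodic points. For $z\in X$ consider the cone
$$\mathcal C_z=\{\xi\in\RR^2:\ |\xi|\le\sigma^{-7}|D\pi(z)\xi|\}.$$
Put $t=\pi(z)$. By (\ref{iter}), the hypothesis of (\ref{gamma}) holds at $t$. Since $F^m(z)=\Psi(t)+O(\delta)$, (\ref{piPsi}) gives $D\pi(F^m(z))\Psi'(t)\ge\frac34\sigma^6$. In particular, the cones have non-empty interior. If $\xi\in\mathcal C_z$ and $D\pi(z)\xi=1$, then
$$\xi'=DF^m(z)\xi=\Psi'(t)+O(\delta^{2/5}\sigma^{-7}).$$
Thus $|\xi'|\le\Theta$ and $D\pi(F^m(z))\xi'\ge\sigma^6/2$, so $\xi'$ lies in the interior of $\mathcal C_{F^m(z)}$. By the cone criterion, $X$ has a dominated splitting.

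Extend $F$ to a diffeomorphism of the sphere, and apply (C). A non-empty hyperbolic set has periodic points in each of its neighborhoods, by the closing lemma. So $X$ contains a periodic simple closed curve. This curve is inessential in $\An$, since $\pi(X)\ne\TT$. It therefore bounds a periodic disk in $\An$, which contains a periodic point. This is a contradiction.
\end{proof}

\subsection{Two-parameter families}
Let $f$ be any $C^r$ critical circle map with $f(0)=f'(0)=0$. Generalizing (\ref{arnold}), put
$$f_{a,\omega}(x)=x+a(f(x)-x)+\omega,\qquad(a,\omega)\in R=[0,a_*]\times[-1,2].$$
Here $a_*>1$ is chosen so that the family is unicritical. Any $a_*$ close to $1$ will do, and for (\ref{arnold}) we can take $a_*=4$.

\begin{thm}\label{th:arc}
Let $F_{a,\omega}$ be a family which is $\eps$-close to $F_{f_{a,\omega}}$ in $C^r(R\times\An)$. If $\eps$ is small enough, then there is a $C^1$ function $a_c(\omega)$, with $\|a_c-1\|_{C^1}=O(\eps^{1/2})$, such that the following holds for every irrational $\rho\in(0,1)$.

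The parameters for which $\Lambda(F_{a,\omega})$ is minimal with rotation number $\rho$ form a simple arc, which joins the line $a=0$ to the curve $a=a_c(\omega)$. At the endpoint on this curve the attractor is a critical circle, as in Theorem~\ref{th:main}(4). At all other points of the arc it is a smooth circle, as in Theorem~\ref{th:main}(3).
\end{thm}

\begin{proof}
Let $G_{a,\omega}$ be given by Theorem~\ref{th:main}, and put $\mu(a,\omega)=\min G'_{a,\omega}$. Then $\mu=1-a+O(\eps^{1/2})$. For $a$ near $1$, the minimum is attained at a single nondegenerate point, which is $O(\eps^{1/2})$-close to $0$. There $\mu$ is $C^1$, with $\partial_a\mu=-1+O(\eps^{1/2})$ and $\partial_\omega\mu=O(\eps^{1/2})$. Hence $\{\mu=0\}$ is a graph $a=a_c(\omega)$ as in the statement. The map $G_{a,\omega}$ is a diffeomorphism for $a<a_c(\omega)$, is critical for $a=a_c(\omega)$, and is not monotone for $a>a_c(\omega)$.

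Fix $\theta\in[0,1]$. The homeomorphisms $G_{\theta a_c(\omega),\omega}$ increase strictly with $\omega$, since their derivative in $\omega$ is $1+O(\eps^{1/2})$. As $\max|f-\id|<1$, their rotation number is at most $0$ for $\omega=-1$ and at least $1$ for $\omega=2$. In a strictly increasing family, an irrational rotation number occurs at most once. So the value $\rho$ is taken at a unique $\omega=\omega_\rho(\theta)$. By uniqueness and continuity of the rotation number, $\omega_\rho$ is continuous. By Theorem~\ref{th:main}, the required arc is $\theta\mapsto(\theta a_c(\omega_\rho(\theta)),\omega_\rho(\theta))$.
\end{proof}

\begin{cor}\label{cor:pujals}
There is $b_0>0$ such that, for $0<|b|<b_0$, the conclusion of Theorem~\ref{th:arc} holds for the family (\ref{pujals}), with $(a,\omega)\in[0,4]\times[-1,2]$. The smooth circles are normally attracting and $C^\infty$, and the critical circles are not $C^1$. Each map of the family has either a periodic orbit or a minimal attractor.
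\end{cor}

\begin{proof}
After the substitution $y\mapsto\sqrt{|b|}\,y$, the family is $O(\sqrt{|b|})$-close to $F_{f_{a,\omega}}$ in $C^r$. The annulus $\An$ then absorbs every orbit in $\TT\times\RR$. The maps are $C^\infty$ diffeomorphisms with Jacobian $b$. Apply Theorems~\ref{th:main} and~\ref{th:arc}, and use the proof of Lemma~\ref{lem:nh} with arbitrarily large $r$.
\end{proof}

The restriction on the parameters is harmless when $|b|\le1/4$. For $a\ge4$, the equation $\frac a{2\pi}\sin2\pi x=\omega-(1-b)n$ has a solution for some $n\in\ZZ$, so (\ref{pujals}) has a fixed point in $\TT\times\RR$. For $0\le a\le4$, an orbit with rotation number $\rho$ satisfies $|\omega-(1-b)\rho|\le2/\pi$. So $\rho\in(0,1)$ forces $\omega\in[-1,2]$.

Finally, the closest returns to the critical point of the attractor scale exactly as they do in one dimension.

\begin{cor}\label{cor:scaling}
In the situation of Theorem~\ref{th:main}(4), let $c$ be the critical point of $G_p$ and put $z_c=Z(c)$. Let $\mathsf p_n/q_n$ be the convergents of $\rho=\rho(G_p)$, and let $f_\rho$ be the critical Arnold map with rotation number $\rho$. Then
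$$\frac{F_p^{q_n}(z_c)-z_c-(\mathsf p_n,0)}{f_\rho^{q_n}(0)-\mathsf p_n}$$
converges to a nonzero vector.
\end{cor}

\begin{proof}
By (D), there is a $C^1$ diffeomorphism $\phi$ with $\phi\circ f_\rho=G_p\circ\phi$ and $\phi(0)=c$. The limit is $(Z\circ\phi)'(0)$, which exists and is nonzero by Theorem~\ref{th:main}(4).
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:linear}}\label{app}

Write $\mathcal Lw=w\circ G-(G'\circ G^m)\cdot w$. We first find $w$ such that $e+\mathcal Lw$ is supported where $G^m$ has a regular inverse.

Let $\chi_0$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi=\chi_0(G'/\eta)$. This function is $\sigma$-tame and supported in $\mathcal V=\{G'\le2\eta\}$. Decompose
$$e=e_*+\sum_{j=0}^{m-1}e_j,\qquad e_j=(\chi\circ G^j)\cdot e .$$
By Lemma~\ref{lem:pert}(b), at most one of the points $t_0,\dots,t_{m-1}$ lies in $\mathcal V$. Hence $e_*$ is supported in the closed set
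$$W_0=\{(p,t):\ G'(t_i)\ge\eta\text{ for }0\le i<m\}.$$

For $0\le j<m$ and $0\le i<m-j$, define
$$w_{j,i}(t)=\frac{e_j(t_i)}{(G^{i+1})'(t_m)},$$
with the value zero off the support of the numerator. On that support $t_{i+j}\in\mathcal V$, and $i+j<m$. So none of the points $t_m,\dots,t_{m+i}$ lies in $\mathcal V$, and the denominator is at least $1/\Theta$ by Lemma~\ref{lem:pert}(c). Thus $w_{j,i}$ is $\sigma$-tame and bounded by $\Theta\delta$.

By the chain rule,
$$(G'\circ G^m)\cdot w_{j,0}=e_j,\qquad(G'\circ G^m)\cdot w_{j,i+1}=w_{j,i}\circ G .$$
Hence, for $w=\sum_{j,i}w_{j,i}$, the sum telescopes:
$$e+\mathcal Lw=e_*+\sum_{j=0}^{m-1}w_{j,m-j-1}\circ G=:\tl e .$$
On the support of $w_{j,m-j-1}\circ G$ we have $t_m\in\mathcal V$, so none of $t_0,\dots,t_{m-1}$ lies in $\mathcal V$. Therefore $\tl e$ is supported in $W_0$. The functions $w$ and $\tl e$ are sums of at most $m^2+1$ tame terms, so they are $\sigma$-tame and bounded by $\Theta\delta$.

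It remains to write $\tl e$ as $g\circ G^m$. We claim that if $G'(t)>\eta/2$, then $t$ is the only preimage of $G(t)$. Indeed, $G'\ge\eta/4$ within distance $c\eta$ of $t$, for some constant $c>0$. Everywhere else $G'\ge-4\sigma$, because $p\in Q(4)$. Since $c\eta^2/4>4\sigma$, the difference $G(t')-G(t)$ has the same sign as $t'-t$, which proves the claim.

Consider the open set
$$W=\{(p,t):\ G'(t_i)>\eta/2\text{ for }0\le i<m\}\supset W_0 .$$
By the claim, $G^m$ maps $W$ diffeomorphically onto an open set, and no point outside $W$ is mapped into that set. By Lemmas~\ref{lem:pert}(c) and~\ref{lem:calc}(i), the inverse of $G^m|_W$ is $\sigma$-regular. Define $g=\tl e\circ(G^m|_W)^{-1}$ on $G^m(W)$, and $g=0$ elsewhere. Then $g$ vanishes outside the closed subset $G^m(W_0)$ of $G^m(W)$. So it is $\sigma$-tame and bounded by $\Theta\delta$, and $g\circ G^m=\tl e$ everywhere. This is (\ref{linear}). \qed

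\begin{thebibliography}{GMM}

\bibitem[CP]{CP} S.~Crovisier and E.~Pujals, \emph{Strongly dissipative surface diffeomorphisms}, Comment. Math. Helv. \textbf{93} (2018), 377--400.

\bibitem[DPU]{DPU} M.~Denker, F.~Przytycki and M.~Urba\'nski, \emph{On the transfer operator for rational functions on the Riemann sphere}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 255--266.

\bibitem[GL]{GL} D.~Gaidashev and D.~Lilja, \emph{Universality but no rigidity for two-dimensional perturbations of almost commuting pairs}, arXiv:2204.02775.

\bibitem[GY]{GY} D.~Gaidashev and M.~Yampolsky, \emph{Renormalization of almost commuting pairs}, Invent. Math. \textbf{221} (2020), 203--236; arXiv:1604.00719.

\bibitem[GoY]{GoY} N.~Goncharuk and M.~Yampolsky, \emph{Rotation domains for maps of bounded type}, arXiv:2605.20376.

\bibitem[GMM]{GMM} P.~Guarino, M.~Martens and W.~de~Melo, \emph{Rigidity of critical circle maps}, Duke Math. J. \textbf{167} (2018), 2125--2188.

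\bibitem[Ha]{Ha} G.~R.~Hall, \emph{Bifurcation of an attracting invariant circle: a Denjoy attractor}, Ergodic Theory Dynam. Systems \textbf{3} (1983), 87--118.

\bibitem[HPS]{HPS} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. \textbf{583}, Springer, 1977.

\bibitem[KMW]{KMW} D.~Kong, J.~E.~Massetti and L.~Wang, \emph{Quantitative persistence and regularity of invariant graphs for dissipative twist maps}, arXiv:2610.35068.

\bibitem[MS]{MS} W.~de~Melo and S.~van~Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem[Mo]{Mo} J.~Moser, \emph{A rapidly convergent iteration method and non-linear partial differential equations, I}, Ann. Scuola Norm. Sup. Pisa \textbf{20} (1966), 265--315.

\bibitem[PoS]{PoS} L.~Polterovich and M.~Sodin, \emph{A growth gap for diffeomorphisms of the interval}, J. Anal. Math. \textbf{92} (2004), 191--209.

\bibitem[PS]{PS} E.~Pujals and M.~Sambarino, \emph{Homoclinic tangencies and hyperbolicity for surface diffeomorphisms}, Ann. of Math. \textbf{151} (2000), 961--1023.

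\bibitem[Sw]{Sw} G.~\'Swi\c atek, \emph{Rational rotation numbers for maps of the circle}, Comm. Math. Phys. \textbf{119} (1988), 109--128.

\bibitem[Wi]{Wi} R.~F.~Williams, \emph{Classification of one dimensional attractors}, in: Global Analysis, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970, 341--361.

\bibitem[Ya]{Ya} M.~Yampolsky, \emph{KAM-renormalization and Herman rings for 2D maps}, C. R. Math. Rep. Acad. Sci. Canada \textbf{43} (2021), 78--86.

\bibitem[Yo]{Yo} J.-C.~Yoccoz, \emph{Il n'y a pas de contre-exemple de Denjoy analytique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{298} (1984), 141--144.

\bibitem[ZZ]{ZZ} J.~Zhang and R.~Zhou, \emph{The breakdown of invariant graphs for dissipative standard maps}, arXiv:2611.40312.

\end{thebibliography}

\end{document}
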